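\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\M}{\mathsf{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\angl}[1]{\langle #1\rangle}
\newcommand{\sG}{\mathbf{G}}
\newcommand{\sL}{\mathbf{L}}
\newcommand{\sH}{\mathbf{H}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\begin{abstract}
Every matroid determines a class in the torus-equivariant cohomology of a
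Grassmannian. For a matroid realizable over $\C$, this is the class of a torus
orbit closure, and by Graham's theorem its Schubert coefficients are
polynomials in the simple roots with nonnegative coefficients. We prove that
this holds for all matroids, which is the equivariant Chow case of the
positivity conjectured by Berget and Fink. We attach to each Schubert variety
a module that stands in for its intersection with the orbit closure, and prove
the Hodge--Riemann relations for that module. Exactness properties of
combinatorial Leray complexes replace the Lefschetz hyperplane theorem and
Kleiman transversality.
\end{abstract}

\title[Equivariant Schubert positivity for matroids]
{Leray complexes and equivariant Schubert positivity for matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The torus $T=(\C^*)^n$ acts on the Grassmannian $\Gr=\Gr(r,n)$. Let $t_i$ be
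the equivariant Chern class of the line $\C e_i$, put $\alpha_i=t_{i+1}-t_i$,
and let $F_m=\angl{e_1,\dots,e_m}$. Write $\Omega_\lambda$ for the Schubert
variety of codimension $|\lambda|$ defined by this flag. The opposite Schubert
varieties $\Omega^\lambda$, of dimension $|\lambda|$, give the dual basis of
$H_T^*(\Gr)$. The class of a $T$-orbit closure depends only on the matroid
$\M$ of a point in the orbit \cite{Spe09,FS12}, and Graham's theorem
\cite{Gra01} shows that
\begin{equation}\label{eq:main}
[\M]=\sum_\lambda c_\lambda(\M)\,[\Omega^\lambda]
\qquad\text{with}\qquad
c_\lambda(\M)\in\Z_{\geq0}[\alpha_1,\dots,\alpha_{n-1}].
\end{equation}

The class $[\M]$ is defined for every matroid, although in general no
subvariety is given to represent it. Berget and Fink \cite[\S9]{BF22}
conjectured that positivity survives, in a sequence of statements that runs
from equivariant $K$-theory down to ordinary cohomology. The statement in
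ordinary cohomology, which is implicit in \cite{Spe09}, concerns the
$c_\lambda(\M)$ of degree zero. After partial results \cite{Ham24,HSVV25}, it
was proved by Larson and Stapledon \cite{LS26} using Hodge--Riemann relations
in higher degrees, and Li \cite{Li26} extended it to flag matroids. To our
knowledge, the equivariant statement has remained open.

Our main result (Theorem~\ref{thm:main}) is that \eqref{eq:main} holds for
every matroid. We also show that the coefficients of each polynomial
$c_\lambda(\M)$ are log-concave along root directions and have M-convex
support. The degree zero case recovers the nonnegativity theorem for matroids
in \cite{LS26}, which we do not use. We do not prove the $K$-theoretic
conjectures.

The equivariant problem has a difficulty of its own. Nonequivariantly, a
Schubert class is a Schur class of a single nef bundle, the dual $S^\vee$ of
the tautological subbundle. Equivariantly, a condition imposed by $F_m$ calls
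for the twist of $S^\vee$ by $t_m$, and in general only the twist by $t_n$ is
nef. The other twists become nef on suitable subbundles, and only after earlier
conditions have been imposed. Without a variety, even this needs proof.

Our complexes resemble the Leray model of Bibby, Denham and Feichtner
\cite{BDF22}. They replace a compactified arrangement complement by a system of
Poincar\'e duality algebras, one for each stratum, joined by Gysin maps. The
strata are described by minors of the matroid, and the resulting complex has
the exactness predicted by geometry even when there is no space. We use similar
exactness properties twice. Exactness at the first term of a dual Leray complex gives an
induction over contractions, which supplies the missing nef classes. Exactness
at the second term shows that the matroid behaves as if it were transverse to
every Schubert variety.

\subsection*{Outline of the paper}
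In \S\ref{sec:found} we collect the linear algebra of polarizations and prove
what we need about Leray complexes.

In \S\ref{sec:bundles} we model fibre products of the projective bundles of
matroids over a toric variety, cut by hyperplanes with varying twists. These
rings satisfy the Hodge--Riemann relations on a cone that grows with each cut
(Theorem~\ref{thm:flagged}).

In \S\ref{sec:schubert} we define a module $N(Z)$ for each Schubert variety
$Z$, and study it under direct images and hyperplane sections.

In \S\ref{sec:combine} we prove the Hodge--Riemann relations for
$N(\Omega_\lambda)$ (Theorem~\ref{thm:HR}). The rings of \S\ref{sec:bundles}
handle conditions imposed by one subspace $F_m$. We then lengthen the flag
$F_a\subset\dots\subset F_b$ from both ends. Positivity for lines in $F_a$ is
carried along when $b$ increases, and positivity for hyperplanes containing
$F_b$ is carried along when $a$ decreases. We deduce \eqref{eq:main} in
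\S\ref{sec:final}.

\section{Linear-algebraic foundations}\label{sec:found}

This section involves no matroids. All vector spaces and cohomology groups are
real.

\subsection{Polarizations}
A \emph{module of degree $d$} is a finite-dimensional graded vector space
$N=N^0\oplus\dots\oplus N^d$ with a nondegenerate symmetric pairing that
matches $N^i$ with $N^{d-i}$. It comes with a finite-dimensional space of
\emph{classes}, which act by commuting self-adjoint operators of degree one.
If $d<0$, then $N=0$.

\begin{definition}[Polarizations]
A class $\ell$ is \emph{Lefschetz} on $N$ if
$\ell^{d-2i}\colon N^i\to N^{d-i}$ is bijective for $2i\leq d$. For such $i$,
an element $u\in N^i$ is \emph{primitive} if $\ell^{d-2i+1}u=0$. A Lefschetz
class \emph{polarizes} $N$ if $(-1)^i\angl{u,\ell^{d-2i}u}>0$ for all nonzero
primitive $u\in N^i$.
\end{definition}

We use two standard facts freely. First, being Lefschetz is an open condition,
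and in a connected family of pairings and Lefschetz classes, either all members
are polarizations or none is. Second, if $\ell$ and $\ell'$ are Lefschetz on
nonzero modules $N$ and $N'$, then $\ell+\ell'$ is Lefschetz on $N\otimes N'$,
and if two of these three classes are polarizations, so is the third. (To pass
from the product to a factor, test on products of primitive elements.)

If $x$ is a self-adjoint operator of degree $e$ that commutes with the classes,
we put
\[
N_x=N/\ker x,\qquad\text{with pairing }\angl{u,xv}.
\]
This is a module of degree $d-e$, and $(N_x)_z=N_{xz}$. We need the following
results from the theory of nilpotent orbits. See \cite{Cat08,AHL25} for
accounts in the present language.

\begin{theorem}\label{thm:cones}
Let $N$ be a module.
\begin{enumerate}[(a)]
\item \cite[Prop.~1.2.2]{KK87} Each connected component of the set of
polarizations is an open convex cone, called a \emph{polarizing cone}.
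\item (Descent \cite{CKS87,KK87,Cat08}.) If $K$ is a polarizing cone and
$x\in\overline K$, then every class in $K$ polarizes $N_x$.
\item (Constancy of the weight filtration \cite{CK82}.) If $x,z\in\overline K$,
then for all $i$ and $e$, the rank of $(x+sz)^e\colon N^i\to N^{i+e}$ is
independent of $s>0$.
\end{enumerate}
\end{theorem}

The next lemma is a familiar limiting argument; compare \cite{dCM05,EW14}.

\begin{lemma}[Rescaling]\label{lem:rescale}
Let $N=\bigoplus_{j\in\Z}N^{(j)}$ be a decomposition into graded subspaces.
Suppose that $\ell$ preserves $j$, that $\eta$ raises $j$ by at most $2$, and
that $\angl{N^{(j)},N^{(j')}}=0$ for $j+j'<0$. Let $\eta^\circ$ be the part of
$\eta$ that raises $j$ by exactly $2$. Let $\angl{-,-}^\circ$ be the part of
the pairing with $j+j'=0$, and assume it is nondegenerate.

If $\ell+\eta^\circ$ is Lefschetz, then so is $\ell+\eps\eta$ for all small
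$\eps>0$, uniformly over compact families of such pairs $(\ell,\eta)$. For
these $\eps$, it is a polarization if and only if $\ell+\eta^\circ$ is one for
$\angl{-,-}^\circ$.
\end{lemma}
\begin{proof}
Let $g$ act on $N^{(j)}$ by $\eps^{j/2}$. As $\eps\to0$, the operator
$g^{-1}(\ell+\eps\eta)g$ tends to $\ell+\eta^\circ$, and $\angl{gu,gv}$ tends
to $\angl{u,v}^\circ$.
\end{proof}

\subsection{The Leray complex}

\begin{definition}[The Leray complex of a module]
Given classes $x_1,\dots,x_p$, put $x_S=\prod_{j\in S}x_j$. The \emph{Leray
complex} is $\bigoplus_S e_S\,N_{x_S}$, where the $e_S$ are exterior monomials
and the differential is induced by $e_j\mapsto x_j$. Its dual is the complex of
signed quotient maps
\begin{equation}\label{eq:leray}
0\longrightarrow N\longrightarrow\bigoplus_j N_{x_j}\longrightarrow
\bigoplus_{j<k}N_{x_jx_k}\longrightarrow\cdots.
\end{equation}
\end{definition}

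\begin{example}
Let $N$ be the Chow ring of a matroid with a building set, and let the $x_j$ be
its boundary classes. By Poincar\'e duality, the nonzero $N_{x_S}$ are the
local De Concini--Procesi algebras of \cite{BDF22}, and the Leray complex is
the complex underlying their model.
\end{example}

Exactness at the first term feeds the inductive step of
\cite{McM93,dCM05,AHK18}.

\begin{lemma}\label{lem:weak}
Suppose that \eqref{eq:leray} is exact at $N$ in degrees $i<d/2$. If
$\ell=\sum c_jx_j$, with all $c_j>0$, polarizes each $N_{x_j}$, then $\ell$ is
Lefschetz on $N$.
\end{lemma}
\begin{proof}
Let $u\in N^i$, with $2i<d$ and $\ell^{d-2i}u=0$. Its image in each $N_{x_j}$
is primitive, and
\[
0=(-1)^i\angl{u,\ell^{d-2i}u}=\sum_jc_j(-1)^i\angl{u,x_j\ell^{d-2i-1}u}.
\]
All terms on the right are nonnegative. Hence every image of $u$ vanishes, and
$u=0$.
\end{proof}

For two classes we also need exactness at the second term. This is a case of
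the purity theorem of \cite{CKS87,KK87}, and it has a short direct proof.

\begin{proposition}\label{prop:exact}
Let $K$ be a polarizing cone of $N$, and let $x,z\in\overline K$ with
$x+z\in K$. Then $N^i\to N_x^i\oplus N_z^i\to N_{xz}^i$ is exact for
$2i+2\leq d$. More generally, for $e\geq1$ and $2i+e+1\leq d$,
\[
\ker(x^ez)\cap N^i=(\ker x^e\cap N^i)+(\ker z\cap N^i).
\]
\end{proposition}
\begin{proof}
Exactness is equivalent to the case $e=1$, which we treat first. Put
$\ell=x+z$ and $q=d-2i-2$. Let $u\in N^i$ satisfy $xzu=0$. Write $xu=\ell w+p$,
where $p\in N^{i+1}$ is primitive, so that $\ell^{q+1}p=0$. With $v=u-w$, we
find
\[
p=xv-zw,\qquad xp=\ell xv,\qquad zp=-\ell zw.
\]
Thus $v$ is primitive in $N_x$ and $w$ is primitive in $N_z$. Both modules are
polarized by $\ell$, by descent. Moreover,
\[
\angl{p,\ell^qp}=\angl{v,x\ell^{q+1}v}+\angl{w,z\ell^{q+1}w}.
\]
After multiplication by $(-1)^i$, the left side is nonpositive and both terms
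on the right are nonnegative. So $xv=zw=0$, and $u=v+w$ as required.

For $e>1$, apply this case to $N_{x^{e-1}}$, which has degree $d-e+1$ and is
polarized by $K$. If $x^ezu=0$, we get $u=v+w$ with $x^ev=0$ and
$x^{e-1}zw=0$. Induction on $e$ applies to $w$.
\end{proof}

\section{A combinatorial model for projective bundles}\label{sec:bundles}

A realization of a matroid gives a vector bundle over a toric variety. Its
projectivization contains an arrangement of hypersurfaces, whose strata are the
bundles of contractions over toric strata. We build the rings of these strata
for arbitrary matroids. For one bundle over a point, they are the truncated
polynomial rings with which the induction in \cite{BDF22} begins.

\subsection{Matroids over a toric variety}\label{ss:setup}
Until \S\ref{ss:equivariant}, we fix a smooth projective complex toric variety
$X$ with fan $\Sigma$, and put $A^i=H^{2i}(X)$. The ring $A$ consists of
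piecewise polynomials on $\Sigma$, modulo the ideal generated by linear
functions \cite{Bri96}. A piecewise linear function has class
$\sum_\rho a_\rho x_\rho$, where $a_\rho$ is its value on the generator of the
ray $\rho$ and $x_\rho$ is the boundary divisor. For a cone $\sigma$, put
$x_\sigma=\prod_{\rho\subseteq\sigma}x_\rho$. Then $A_\sigma:=A_{x_\sigma}$ is
the cohomology of the corresponding orbit closure $X_\sigma$. The letter $h$
always denotes a real ample class on $X$.

We also fix integral piecewise linear functions $t_1,\dots,t_n$ on $\Sigma$
such that
\begin{enumerate}[(i)]
\item on each cone, each $t_i-t_j$ is everywhere $\geq0$ or everywhere $\leq0$;
\item each class $t_{i+1}-t_i$ is nef.
\end{enumerate}

Let $\M$ be a matroid on $[n]$. A basis $B$ is \emph{minimal at $w$} if it
minimizes $\sum_{i\in B}t_i(w)$. We denote the minimum by $\nu_\M(w)$. By (i),
the greedy algorithm gives, for each maximal cone $\tau$, a basis $B_\tau$ that
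is minimal at every point of $\tau$. All bases that are minimal at a point have
the same multiset of weights there. Hence symmetric polynomials in
$(t_i)_{i\in B_\tau}$, or in $(t_i)_{i\notin B_\tau}$, glue to piecewise
polynomials.

\begin{definition}[Tautological classes, after \cite{BEST23}]
Define $c(S_\M),c(Q_\M)\in A$ and $p_\M(y)\in A[y]$ by the following formulas
on each maximal cone $\tau$:
\[
c(S_\M)=\prod_{i\in B_\tau}(1+t_i),\qquad
c(Q_\M)=\prod_{i\notin B_\tau}(1+t_i),\qquad
p_\M(y)=\prod_{i\in B_\tau}(y+t_i).
\]
\end{definition}

\begin{lemma}\label{lem:contract}
Let $w$ lie in the relative interior of a cone $\sigma$.
\begin{enumerate}[(a)]
\item If no basis minimal at $w$ meets $[m]$, then $p_\M(y)$ divides
$\prod_{i>m}(y+t_i)$ in $A_\sigma[y]$.
\item Suppose that $i$ belongs to a basis minimal at $w$. Let $\M'$ be $\M/i$
with $i$ restored as a loop, and put $\mu=\nu_\M-\nu_{\M'}$. Then
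$p_\M(y)=(y+\mu)\,p_{\M'}(y)$. In $A_\sigma$, the class $t_i-\mu$ is a
nonnegative combination of the boundary divisors of $X_\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Divide by the monic polynomial $p_\M$ over the ring of piecewise
polynomials. For $\tau\supseteq\sigma$, the basis $B_\tau$ avoids $[m]$, so the
remainder vanishes on $\tau$. The remainder is therefore killed by $x_\sigma$.

(b) An element in the $\M$-closure of its predecessors is also in their
$\M'$-closure. So, for any order, the greedy basis of $\M'$ is contained in
that of $\M$. This gives the factorization. Adding $i$ to a basis of $\M'$
gives a basis of $\M$, so the function $t_i-\mu$ is nonnegative. It vanishes at
$w$, and hence on all rays of $\sigma$.
\end{proof}

\subsection{Sections with varying twists}
Choose a cone $\sigma$, matroids $\M_1,\dots,\M_k$ on $[n]$ of ranks
$r_1,\dots,r_k$, a subset $J\subseteq[k]$, and $m_1,\dots,m_k\in[n]$. Put
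$m_0=\max_{j\geq1}m_j$.

\begin{definition}[The ring of a stratum]\label{def:R}
Let
\[
R=A_\sigma[y_0,\dots,y_k]\Big/\Big(p_{\M_1}(y_1),\dots,p_{\M_k}(y_k),\
\prod_{j\in J}(y_0-y_j)\Big),
\qquad
\omega=\prod_{j=1}^k\prod_{i>m_j}(y_j+t_i).
\]
\end{definition}

The ring $R$ is zero if $J=\emptyset$ or some $r_j=0$. Otherwise it is an
iterated extension by monic polynomials, and the monomials dividing
$y_0^{|J|-1}\prod_{j\geq1}y_j^{r_j-1}$ form a basis over $A_\sigma$. Taking the
degree on $X_\sigma$ of the coefficient of this top monomial defines a map
$\deg_R$, which makes $R$ a Poincar\'e duality algebra.

For the projective bundles of matroids with no hyperplane sections, the
Hodge--Riemann relations are due to Larson and Partida \cite{LP26}. The feature
of the next theorem that matters here is that the cone grows as the $m_j$
decrease.

\begin{theorem}\label{thm:flagged}
For all $h$ and all $s_0,\dots,s_k>0$, the module $N=R_\omega$ is polarized by
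\begin{equation}\label{eq:ell}
\ell=h+\sum_{j=0}^ks_j(y_j+t_{m_j}).
\end{equation}
\end{theorem}
\begin{proof}
We use induction on $\dim X_\sigma+|J|+\sum_{j\geq1}(r_j+n-m_j)$, and we may
assume $N\neq0$. The classes \eqref{eq:ell} form a convex set. So it suffices
to show that one of them is a polarization and that all of them are Lefschetz.

\emph{One class is a polarization.} Suppose first that all $m_j=n$, so that
$N=R$. Let $f$ be the degree of the top monomial, and place the
$A_\sigma$-multiples of the basis monomials of degree $e$ in $N^{(2e-f)}$.
Lemma~\ref{lem:rescale} applies to $h$ and $\eta=\sum_{j\geq0}(y_j+t_n)$. The
limit is the cohomology of $X_\sigma\times\Phi$, where $\Phi$ is the bundle of
lines in $\bigoplus_{j\in J}\mathcal O(-y_j)$ over $\prod_j\P^{r_j-1}$. The
class $h+\sum_{j\geq0}y_j$ is ample there, so $h+\eps\eta$ polarizes $N$.

If instead $m_j<n$ for some $j\geq1$, let $N^+$ be the module with $m_j$
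increased by one. Then $N=(N^+)_{y_j+t_{m_j+1}}$. By induction and descent, the
classes \eqref{eq:ell} for $N^+$ polarize $N$. By (ii), they are among the
classes \eqref{eq:ell} for $N$.

\emph{Every class is Lefschetz.} Fix $w$ in the relative interior of $\sigma$.
Since $\omega\neq0$ in $R$, Lemma~\ref{lem:contract}(a) gives, for each
$j\geq1$, an element $i_j\leq m_j$ in a basis of $\M_j$ that is minimal at $w$.
Take $\M_j'$ and $\mu_j$ from Lemma~\ref{lem:contract}(b), and put
$z_j=y_j+\mu_j$. Choose $g\in J$ and put $z_0=y_0-y_g$. Then
\begin{align*}
y_j+t_{m_j}&=z_j+(t_{i_j}-\mu_j)+(t_{m_j}-t_{i_j})\qquad(j\geq1),\\
y_0+t_{m_0}&=z_0+(y_g+t_{m_g})+(t_{m_0}-t_{m_g}).
\end{align*}
The last term in each line is nef, and can be absorbed into $h$. An ample class
on $X_\sigma$ is a positive combination of all its boundary divisors $x_\rho$.
Hence $\ell$ is a positive combination of these $x_\rho$ and of
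$z_0,\dots,z_k$.

Consider the complex \eqref{eq:leray} for this family of classes. They generate
the algebra $N$, so by Poincar\'e duality the complex is exact at $N$ below the
top degree. Comparing degree maps identifies the modules in the next term:
\begin{itemize}
\item $N_{x_\rho}$ is obtained by replacing $\sigma$ with $\sigma+\rho$;
\item $N_{z_j}$, for $j\geq1$, by replacing $\M_j$ with $\M_j'$;
\item $N_{z_0}$ by removing $g$ from $J$.
\end{itemize}
By induction, $\ell$ polarizes all of them. Lemma~\ref{lem:weak} completes the
proof.
\end{proof}

\section{A combinatorial model for Schubert strata}\label{sec:schubert}

Fix a matroid $\M$ of rank $r$ on $[n]$, with $0<r<n$. A realization of $\M$
would give a section of the Grassmann bundle of $E=\bigoplus_i\mathcal O(t_i)$
over $X$. The cohomology class of that section exists for every $\M$, and we
let it act on the intersection cohomology of actual Schubert varieties.

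\subsection{Defining the modules}
We consider varieties of partial flags in $\C^n$ with an $r$-dimensional member
$V$. A \emph{Schubert variety} is an irreducible closed subvariety $Z$ of one
of these that is stable under the upper triangular group. Since $Z$ is
$T$-stable, the split bundle $E$ gives an associated bundle $Z_X\to X$ with
fibre $Z$. Let $\IC_Z$ be the intersection complex of $Z_X$, normalized to be
perverse, and put $\IH(Z)^i=\IH^{2i}(Z_X)$.

The variety $Z_X$ is paved by affine spaces, the products of cells of $X$ with
Schubert cells. The cohomology sheaves of $\IC_Z[-\dim Z_X]$ are constant along
these cells and vanish in odd degrees \cite{KL80}. It follows that $Z_X$ has no
odd intersection cohomology. The same holds, with compact supports, for the
complement of $Z'_X$ when $Z'\subset Z$ is a Schubert variety. All classes have
Hodge type $(i,i)$, because $Z_X$ is resolved by a Bott--Samelson tower of
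$\P^1$-bundles over $X$. The Hodge--Riemann relations for intersection
cohomology \cite{Sai88,dCM05} therefore say that ample classes polarize
$\IH(Z)$. Here and in the relative hard Lefschetz theorem we allow real
classes; see \cite{Sai90,AHL25}.

The $A$-algebra $H^*(\Gr_X)$ is generated by $c(V)$ and $c(E/V)$, subject to
$c(V)c(E/V)=c(E)$. So there is an $A$-algebra map
\[
\ev\colon H^*(\Gr_X)\to A,\qquad c(V)\mapsto c(S_\M),\quad
c(E/V)\mapsto c(Q_\M).
\]
Let $\delta\in H^{2r(n-r)}(\Gr_X)$ be the class with
$\int\delta\gamma=\int_X\ev(\gamma)$ for all $\gamma$. By Poincar\'e duality,
$\delta\gamma=\delta\ev(\gamma)$.

\begin{definition}[The module of a Schubert variety]
Let $N(Z)=\IH(Z)_\delta$. This is a module of degree
$d(Z)=\dim X+\dim Z-r(n-r)$, with space of classes $H^2(Z_X)$.
\end{definition}

For example, $N(\Gr)=A$. For $0\leq a\leq b\leq n$, let $P[a,b]$ be the
stabilizer of $F_a,F_{a+1},\dots,F_b$ in $\mathrm{GL}_n$. For $a\geq1$ and
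$b\leq n-1$ respectively, we use the following Schubert varieties and classes,
where $L$ is a line and $H$ is a hyperplane:
\begin{align*}
Y_a&=\{(L,V)\colon L\subseteq V\cap F_a\},&\xi_a&=c_1(L^\vee)+t_a,\\
Y^b&=\{(V,H)\colon V+F_b\subseteq H\},&\eta_b&=c_1(E/H)-t_{b+1}.
\end{align*}
Both classes are relatively ample over $\Gr_X$. The $P[a,b]$-orbits in $\Gr$
are classified by the numbers $\dim(V\cap F_m)$ for $a\leq m\leq b$. The orbits
in $Y_a$ are their nonempty preimages, since the stabilizer of $V$ acts
transitively on the lines in $V\cap F_a$. The same holds for $Y^b$.

\subsection{Direct images}\label{ss:direct}
Let $f\colon Z\to Y$ be a map of $P[a,b]$-stable Schubert varieties that
forgets some members of the flag other than $V$. The decomposition theorem
\cite{BBD82} gives
\begin{equation}\label{eq:decomp}
Rf_*\IC_Z\cong\bigoplus_W\bigoplus_j\IC_W[-j]\otimes\Lambda_W^{(j)}.
\end{equation}
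Here $W$ runs over the $P[a,b]$-orbit closures in $Y$. No local systems occur,
because the bundle of an orbit is smooth with a dense affine cell, and so is
simply connected. We call $W$ a \emph{support} of $f$ if
$\Lambda_W=\bigoplus_j\Lambda_W^{(j)}$ is nonzero. Place $\Lambda_W^{(j)}$ in
degree $(\dim Z-\dim W+j)/2$. The induced decomposition of $\IH(Z)$ is linear
over $H^*(Y_X)$, so it is preserved by $\delta$, and
\begin{equation}\label{eq:Ndecomp}
N(Z)=\bigoplus_jN(Z)^{(j)},\qquad
N(Z)^{(j)}=\bigoplus_WN(W)\otimes\Lambda_W^{(j)}.
\end{equation}
Since the $\IC_W$ are simple perverse sheaves,
\begin{equation}\label{eq:hom}
\operatorname{Hom}(\IC_W[-j],\IC_{W'}[-j'])=
\begin{cases}
0&\text{if $j'>j$, or if $j'=j$ and $W\neq W'$,}\\
\R&\text{if $j'=j$ and $W=W'$.}
\end{cases}
\end{equation}

\begin{proposition}\label{prop:direct}
Let $\eta$ be $f$-ample, and let $\ell\in H^2(Y_X)$ be Lefschetz on $N(W)$ for
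every support $W$. Then $\ell+\eps\eta$ is Lefschetz on $N(Z)$ for all small
$\eps>0$, uniformly over compact families of such $(\ell,\eta)$. For these
$\eps$, it polarizes $N(Z)$ if and only if $\ell$ polarizes $N(W)$ for every
support $W$.
\end{proposition}
\begin{proof}
Apply \eqref{eq:hom} to $\eta\colon Rf_*\IC_Z\to Rf_*\IC_Z[2]$. We see that
$\eta$ raises $j$ by at most $2$, and that $\eta^\circ$ acts through the
factors $\Lambda_W$. It is Lefschetz on each $\Lambda_W$, by the relative hard
Lefschetz theorem \cite{BBD82}.

Next apply \eqref{eq:hom} to the Verdier self-duality of $Rf_*\IC_Z$. We see
that the pairing on $\IH(Z)$ vanishes for $j+j'<0$. Its leading part is the
orthogonal sum, over $W$, of the pairing on $\IH(W)$ tensored with a
nondegenerate pairing on $\Lambda_W$.

Thus Lemma~\ref{lem:rescale} applies both to $\IH(Z)$, with limit
$\bigoplus\IH(W)\otimes\Lambda_W$, and to $N(Z)$, with limit
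$\bigoplus N(W)\otimes\Lambda_W$. Take an ample class $\ell'$ on $Y_X$. It
polarizes each $\IH(W)$, and $\ell'+\eps\eta$ polarizes $\IH(Z)$. Hence
$\eta^\circ$ polarizes each $\Lambda_W$. The claims about $N(Z)$ follow.
\end{proof}

\subsection{Hyperplane sections}
In geometry, a general translate of a subvariety is transverse to all Schubert
strata. As a result, an ample class on the base polarizes each summand of a
direct image. Proposition~\ref{prop:exact} shows that this consequence passes
to a hyperplane section.

\begin{proposition}[Transversality]\label{prop:cut}
Let $a\leq b\leq n-2$, and let $Y$ be $\Gr$ or $Y_a$. Let
$Z\subseteq Y\times_{\Gr}Y^b$ be a $P[a,b]$-stable Schubert variety, and let
$Z'\subset Z$ be the locus where $F_{b+1}\subseteq H$. Suppose that
$\ell\in H^2(Y_X)$ satisfies:
\begin{enumerate}[(a)]
\item $\ell$ is Lefschetz on $N(W)$ for every support $W$ of $Z\to Y$;
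\item $\ell+s\eta_b$ polarizes $N(Z)$ for all $s>0$.
\end{enumerate}
Then $\ell$ polarizes $N(W')$ for every support $W'$ of $Z'\to Y$.
\end{proposition}
\begin{proof}
Write $\eta=\eta_b$ and $d=d(Z)$. The group $P[a,b]$ acts transitively on the
space $\P^{n-b-1}$ of hyperplanes containing $F_b$. So $Z$ is a Zariski locally
trivial bundle over that space, and $Z'$ is the preimage of a hyperplane.
Hence $Z'$ is a Schubert variety, and $\IC_Z$ restricts to $\IC_{Z'}[1]$. The
divisor $Z'_X$ is the zero locus of $F_{b+1}/F_b\to E/H$, so its class is
$\eta$.

The restriction $\IH(Z)\to\IH(Z')$ is surjective, by the vanishing of odd
cohomology with compact supports on the complement. The restrictions of $u$
and $v$ pair to $\angl{u,\eta v}$. Therefore $N(Z')=N(Z)_\eta$. By (b) and
descent, $\ell+s\eta$ polarizes $N(Z')$ for all $s>0$. By
Proposition~\ref{prop:direct}, it now suffices to prove that $\ell$ is
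Lefschetz on each $N(W')$.

Suppose that $u'\in N(W')$ has degree $(d(W')-e)/2$, where $e\geq1$, and that
$\ell^eu'=0$. By duality, there is a nonzero $v\in\Lambda_{W'}^{(j)}$ with
$j\leq0$. The element $u'\otimes v$ of $N(Z')^{(j)}$ has degree $i$, where
\[
2i+e+1=d+j\leq d.
\]
Lift it to $u\in N(Z)^i$. Then $\ell^e\eta u=0$. By
Proposition~\ref{prop:exact}, we can change the lift by an element of
$\ker\eta$ so that $\ell^eu=0$.

A component of $u$ in $N(W)\otimes\Lambda_W^{(j')}$ involves the degree $i'$
part of $N(W)$, where $d(W)-2i'=e+1+j'-j$. By (a), $\ell^e$ is injective there
when $j'\geq j-1$. So $u$ has components only with $j'\leq j-2$. Restriction is
induced by a morphism $Rf_*\IC_Z\to Rf_*\IC_{Z'}[1]$, which raises the index
$j'$ by at most one, by \eqref{eq:hom}. Thus the image of $u$ has no component
in $N(Z')^{(j)}$, and $u'=0$.
\end{proof}

\section{Combining the two models}\label{sec:combine}

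We first reduce the Hodge--Riemann relations for $N(\Omega_\lambda)$ to two
propositions, and then prove those in turn.

\subsection{The Hodge--Riemann relations}

\begin{theorem}\label{thm:HR}
Every ample class $h$ on $X$ polarizes $N(\Omega_\lambda)$, for every
$\lambda$.
\end{theorem}

For $0\leq a\leq b\leq n$, consider the following statements, each for all $h$
and all $s>0$. The second requires $a\geq1$, and the third requires
$b\leq n-1$.
\begin{itemize}
\item $\sG[a,b]$: the class $h$ polarizes $N(W)$ for each $P[a,b]$-orbit
closure $W\subseteq\Gr$.
\item $\sL[a,b]$: the class $h+s\xi_a$ polarizes $N(W)$ for each $P[a,b]$-orbit
closure $W\subseteq Y_a$.
\item $\sH[a,b]$: the class $h+s\eta_b$ polarizes $N(W)$ for each
$P[a,b]$-orbit closure $W\subseteq Y^b$.
\end{itemize}
These statements have a duality. Replace $\C^n$ by its dual with the reversed
dual basis, $t_i$ by $-t_{n+1-i}$, and $\M$ by its dual matroid with the ground
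set reversed. Conditions (i) and (ii) are preserved, and minimal bases are
replaced by their complements. So $V\mapsto V^\perp$ respects $\ev$ and
$\delta$. It replaces $[a,b]$ by $[n-b,n-a]$ and exchanges $\sL$ with $\sH$.

\begin{proof}[Proof of Theorem~\ref{thm:HR}]
The statement $\sG[0,0]$ holds because $N(\Gr)=A$. Suppose that $\sG[m,m]$
holds, with $m\leq n-2$. The dual of Proposition~\ref{prop:one} gives
$\sH[m,m]$. Proposition~\ref{prop:longer} then gives $\sG[m,m+1]$, which
includes $\sG[m+1,m+1]$. Using Proposition~\ref{prop:one} and its dual again,
we obtain all three statements for $[m,m]$, whenever $1\leq m\leq n-1$.

For $1\leq a<b\leq n-1$, we use induction on $b-a$.
Proposition~\ref{prop:longer}, applied to $[a,b-1]$, gives $\sG[a,b]$ and
$\sL[a,b]$. Its dual, applied to $[a+1,b]$, gives $\sH[a,b]$. The theorem is
the statement $\sG[1,n-1]$.
\end{proof}

\subsection{Conditions imposed by one subspace}
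We pass from products of projective bundles to Grassmann bundles by taking
antiinvariants, following Ellingsrud--Str{\o}mme \cite{ES89} and Martin
\cite{Mar00}. For $1\leq k\leq\min(r,m)$, let
\[
Z_k=\{(L,U,V)\colon L\subseteq U\subseteq V\cap F_m,\ \dim U=k\}.
\]
This Schubert variety is a tower of Grassmann bundles over $\Gr(k,F_m)$.

\begin{lemma}\label{lem:anti}
The module $N(Z_k)$ has a polarizing cone whose closure contains $h$ and
$\xi_m$.
\end{lemma}
\begin{proof}
Let $y_0=c_1(L^\vee)$, and let $y_1,\dots,y_k$ be the Chern roots of $U^\vee$.
The cohomology of $(Z_k)_X$ is generated over $A$ by the Chern classes of $L$,
$U$ and $V$, and $c(V)=c(S_\M)$ in $N(Z_k)$. So $N(Z_k)$ is the quotient of
$A[y_0][y_1,\dots,y_k]^{S_k}$ by the radical of the form
$(g,g')\mapsto\int\delta gg'$.

Take $R$ and $\omega$ as in Definition~\ref{def:R}, with $\sigma=0$, $J=[k]$,
all $\M_j=\M$ and all $m_j=m$. Inside the bundle of all flags
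$L\subseteq U\subseteq V$, the variety $(Z_k)_X$ is the transverse zero locus
of $U\to E/F_m$. Its class is therefore $\omega$. Put
$\Delta=\prod_{1\leq i<j\leq k}(y_i-y_j)$ and $\kappa=\binom k2$. The
pushforward of a symmetric polynomial from the Grassmann bundle $\Gr(k,V)$ is
$(-1)^\kappa/k!$ times the pushforward of its product with $\Delta^2$ from the
fibre power $\P(V)^k$. Indeed, the two localization formulas agree term by
term. Pushing forward to $\Gr_X$ and applying $\ev$, we obtain
\[
\int_{(Z_k)_X}\delta g=\frac{(-1)^\kappa}{k!}\deg_R(g\,\Delta^2\omega).
\]
Every antiinvariant polynomial is $\Delta$ times an invariant one. Hence
$g\mapsto g\Delta$ identifies $N(Z_k)$ with the $S_k$-antiinvariant part of
$R_\omega$, which is an orthogonal summand. The identification raises degrees
by $\kappa$ and multiplies the pairing by $(-1)^\kappa k!$, so it respects
polarizations. By Theorem~\ref{thm:flagged}, the classes
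$h+s\xi_m+s'\sum_{j\geq1}(y_j+t_m)$ polarize $N(Z_k)$ for all $s,s'>0$.
\end{proof}

\begin{proposition}\label{prop:one}
For $1\leq m\leq n$, the statement $\sG[m,m]$ implies $\sL[m,m]$.
\end{proposition}
\begin{proof}
Let $W\subseteq Y_m$ be the closure of the orbit on which
$\dim(V\cap F_m)=k$. By $\sG[m,m]$ and Proposition~\ref{prop:direct} for
$W\to\Gr$, the class $h+s\xi_m$ polarizes $N(W)$ for small $s>0$.

The map $Z_k\to W$ is birational. By \eqref{eq:Ndecomp}, $N(W)$ is therefore a
graded direct summand of $N(Z_k)$, as a module over $\R[h,\xi_m]$. By
Lemma~\ref{lem:anti} and Theorem~\ref{thm:cones}(c), the rank of $(h+s\xi_m)^e$
on $N(Z_k)^i$ is independent of $s>0$. Its ranks on the summand and on a
complement are lower semicontinuous and have constant sum, so both are
constant. Thus $h+s\xi_m$ is Lefschetz on $N(W)$ for all $s>0$, and it remains
a polarization.
\end{proof}

\subsection{Lengthening the flag}
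In order to carry a line through a section defined by a hyperplane, we need
both kinds of positivity in a single cone.

\begin{lemma}\label{lem:merge}
Assume $\sG[a,b]$, $\sL[a,b]$ and $\sH[a,b]$. Let
$Z\subseteq Y_a\times_{\Gr}Y^b$ be a $P[a,b]$-stable Schubert variety. Then
$h+s\xi_a+s'\eta_b$ polarizes $N(Z)$ for all $s,s'>0$.
\end{lemma}
\begin{proof}
Fix $h$, and write $\xi=\xi_a$ and $\eta=\eta_b$. By
Proposition~\ref{prop:direct} for $Z\to\Gr$, the class
$h+\eps(\xi+\theta\eta)$ is a polarization for small $\eps>0$, uniformly for
$\theta$ in compact subsets of $(0,\infty)$. These classes lie in one
polarizing cone $K$. By the same proposition for $Z\to Y_a$, the classes
$h+s\xi+\eps\eta$, for $s>0$ and small $\eps>0$, lie in one polarizing cone
$K'$. The closure of $K'$ contains $\xi$.

We claim that $K=K'$. Choose a decomposition \eqref{eq:decomp} for $Z\to Y_a$,
with index $j$. For each support $W$, choose one for $W\to\Gr$, with index
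$j_1$. Together they give a decomposition for $Z\to\Gr$, with index $j+j_1$.
The class $h$ preserves both indices. The class $\xi$ preserves $j$ and raises
$j_1$ by at most $2$. The class $\eta$ raises each of $j$ and $j+j_1$ by at
most $2$.

Conjugate $h+\eps\xi+\eps\theta\eta$ by $\eps^{(j+j_1)/2}\theta^{j/2}$, as in
Lemma~\ref{lem:rescale}. The result is a polynomial in $\sqrt\eps$ and
$\sqrt\theta$. Its constant term is $h+\xi^\circ+\eta^\circ$, whose three terms
act on the three factors of the summands
$N(W_1)\otimes\Lambda_{W_1}\otimes\Lambda_W$. Here $W_1$ runs over the supports
of $W\to\Gr$. Each term is Lefschetz on its factor, so the sum is Lefschetz.
Hence there is an $\eps_0>0$ such that $h+\eps\xi+\eps\theta\eta$ is Lefschetz
whenever $0<\eps,\theta\leq\eps_0$. This connected family meets $K$, when
$\theta=\eps_0$ and $\eps$ is small. It meets $K'$ when $\eps=\eps_0$ and
$\theta$ is small. The claim follows.

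Thus $\xi\in\overline K$. Exchanging the roles of $Y_a$ and $Y^b$ gives
$\eta\in\overline K$. Since $K$ is an open convex cone that contains
$h+\eps(\xi+\eta)$ for all small $\eps$, it contains $h+s\xi+s'\eta$.
\end{proof}

\begin{proposition}\label{prop:longer}
Let $0\leq a\leq b\leq n-2$. Then $\sG[a,b]$ and $\sH[a,b]$ imply
$\sG[a,b+1]$. If $a\geq1$ and $\sL[a,b]$ holds as well, then so does
$\sL[a,b+1]$.
\end{proposition}
\begin{proof}
Take $(Y,\ell)=(\Gr,h)$ for the first claim, and $(Y,\ell)=(Y_a,h+s\xi_a)$ for
the second. Let $O\subseteq Y$ be a $P[a,b]$-orbit, and let $c$ be the
codimension of $V+F_b$ in $\C^n$ along $O$. Let $O'\subseteq O$ be the closed
subset where $F_{b+1}\subseteq V+F_b$. The $P[a,b+1]$-orbits in $O$ are $O'$
and $O\setminus O'$, when these are nonempty. By hypothesis, $\ell$ polarizes
$N(\overline O)$. So we only need to treat $W'=\overline{O'}$ when
$\emptyset\neq O'\neq O$. In this case $c\geq1$.

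The preimage of $O$ in $Y\times_{\Gr}Y^b$ is a $\P^{c-1}$-bundle over $O$. Let
$Z$ be its closure. Hypothesis (a) of Proposition~\ref{prop:cut} holds by
$\sG[a,b]$ in the first case and by $\sL[a,b]$ in the second. Hypothesis (b)
holds by $\sH[a,b]$ in the first case and by Lemma~\ref{lem:merge} in the
second.

It remains to show that $W'$ is a support of $Z'\to Y$, which is the usual
computation for a Radon transform. The fibres of this map are $\P^{c-1}$ over
$O'$ and $\P^{c-2}$ over $O\setminus O'$, where $\P^{-1}=\emptyset$. The only
possible supports that meet $O$ are $\overline O$ and $W'$. The stalks of
$\IC_{\overline O}$ have constant dimension along $O$, whereas the stalks of
the direct image do not. So $W'$ is a support.
\end{proof}

\section{The Hodge--Riemann relations and positivity}\label{sec:final}

We now read off inequalities from Theorem~\ref{thm:HR}, and choose $X$ so that
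they become statements about the polynomials $c_\lambda(\M)$.

\subsection{Double Schur classes}
Put $s_\lambda(\M)=\ev[(\Omega_\lambda)_X]\in A^{|\lambda|}$. On a maximal cone
$\tau$, this is the restriction of the equivariant class $[\Omega_\lambda]$ to
the fixed point $B_\tau$, evaluated at the functions $t_1,\dots,t_n$.

A homogeneous polynomial of degree $d$ with positive coefficients is
\emph{Lorentzian} if each of its derivatives of order $d-2$ has exactly one
positive eigenvalue. Limits of such polynomials, including zero, are also
Lorentzian. If $\sum a_\gamma u^\gamma/\gamma!$ is Lorentzian, then its support
is M-convex and $a_\gamma^2\geq a_{\gamma+e_i-e_j}a_{\gamma-e_i+e_j}$
\cite{BH20}.

\begin{corollary}\label{cor:lorentz}
Let $d=\dim X-|\lambda|\geq0$. For nef classes $D_1,\dots,D_p$ on $X$, the
polynomial $\int_Xs_\lambda(\M)(u_1D_1+\dots+u_pD_p)^d$ is Lorentzian. In
particular, its coefficients are nonnegative.
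\end{corollary}
\begin{proof}
We may assume that the $D_i$ are ample. The module $N=N(\Omega_\lambda)$ has
degree $d$, and $N^0$ is spanned by the image of $1\in\IH(\Omega_\lambda)^0$.
For $g\in A^d$ we have $\angl{1,g\cdot1}=\int_Xs_\lambda(\M)g$. If $N^0=0$, the
polynomial is zero.

Otherwise, let $x$ be a product of at most $d$ of the $D_i$. By
Theorem~\ref{thm:HR} and descent, ample classes polarize $N_x$. The Lefschetz
property at each step shows that $N_x^0$ is still one-dimensional. When $x$ has
degree $d$, we get $\angl{1,x\cdot1}>0$. When $x$ has degree $d-2$, the pairing
on $N_x^1$ has exactly one positive eigenvalue, and so does its pullback to the
span of the $D_i$.
\end{proof}

\subsection{Equivariant Schubert coefficients}\label{ss:equivariant}
We recall the localization formula for $[\M]$, which is the leading term of the
$K$-class of \cite{Spe09,FS12}; see also \cite{BF22,BEST23}. Let $\Gamma$ be
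the quotient of $\Z^n$ by the indicator vectors of the connected components of
$\M$. Choose a unimodular projective fan $\Sigma_0$ in $\Gamma_\R$ that refines
the inner normal fan of the base polytope. For a maximal cone $\sigma$, let
$B_\sigma$ be the basis of minimum weight on $\sigma$. Let
$e_\sigma\in\Z[t_1,\dots,t_n]$ be the product of the linear forms dual to its
ray generators. Then
\begin{equation}\label{eq:loc}
c_\lambda(\M)=\int_{\Gr}[\M]\,[\Omega_\lambda]
=\sum_\sigma\frac{[\Omega_\lambda]|_{B_\sigma}}{e_\sigma}.
\end{equation}
The right side is an equivariant integral over the toric variety of $\Sigma_0$.
It is a homogeneous polynomial in $\alpha_1,\dots,\alpha_{n-1}$ with integer
coefficients, of degree $|\lambda|-\operatorname{rank}\Gamma$.

\begin{theorem}[Equivariant positivity]\label{thm:main}
Let $\M$ be any matroid on $[n]$, and write
$c_\lambda(\M)=\sum_\gamma c_\gamma\alpha^\gamma$. Then every $c_\gamma$ is a
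nonnegative integer. Moreover, the set $\{\gamma\colon c_\gamma\neq0\}$ is
M-convex, and $c_\gamma^2\geq c_{\gamma+e_i-e_j}\,c_{\gamma-e_i+e_j}$ for all
$\gamma$, $i$ and $j$.
\end{theorem}
\begin{proof}
The cases $r=0$ and $r=n$ are trivial. Otherwise we use an approximation to the
Borel construction, as in Anderson's proof of Graham's theorem \cite{And07}.
Take a positive integer $q\geq\deg c_\lambda(\M)$. Let $\Sigma_1$ be the fan of
$(\P^q)^{n-1}$, and let $z_1,\dots,z_{n-1}$ be integral piecewise linear
functions on $\Sigma_1$ that represent the hyperplane classes. Identify
$\Gamma$ with the sublattice of $\Z^n$ on which one chosen coordinate in each
component vanishes. On $\Gamma_\R\times\R^{q(n-1)}$, define
\[
t_i(w,v)=w_i+z_1(v)+\dots+z_{i-1}(v).
\]
Let $\bar t(w,v)\in\Gamma_\R$ be the image of the vector $(t_i(w,v))_i$. The
map $(w,v)\mapsto(\bar t(w,v),v)$ is a homeomorphism, and it is an integral
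shear over each cone of $\Sigma_1$. Pulling back $\Sigma_0\times\Sigma_1$
therefore gives a complete unimodular fan. Choose a unimodular projective
refinement $\Sigma$ that satisfies condition (i) of \S\ref{ss:setup}. Condition
(ii) also holds, because $t_{i+1}-t_i$ has the class of $z_i$.

Let $g$ be a monomial in the $z_i$ of degree $d=\dim X-|\lambda|$. Integrals
are unchanged by refinement, so we may localize on the pulled-back fan. Summing
first over the cones of $\Sigma_0$ and using \eqref{eq:loc}, we find
\[
\int_Xs_\lambda(\M)\,g
=\sum_{\tau}\frac{\big(c_\lambda(\M)(t(w,v))\,g(v)\big)|_\tau}{e_\tau(v)},
\]
where $\tau$ runs over the maximal cones of $\Sigma_1$. This expression is a
constant, so we may set $w=0$. It then becomes the localization formula for
$\int_{(\P^q)^{n-1}}\big(\sum_\gamma c_\gamma z^\gamma\big)g$. Writing
$\mathbf q=(q,\dots,q)$, we conclude that
\[
\frac1{d!}\int_Xs_\lambda(\M)\Big(\sum_iu_iz_i\Big)^d
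=\sum_\gamma c_\gamma\,\frac{u^{\mathbf q-\gamma}}{(\mathbf q-\gamma)!}.
\]
By Corollary~\ref{cor:lorentz}, this polynomial is Lorentzian. All three
assertions follow, since $\gamma\mapsto\mathbf q-\gamma$ preserves
M-convexity.
\end{proof}

\begin{example}
For the uniform matroid $U_{2,4}$, the orbit closure is a quadric section of
$\Gr(2,4)$, with class $t_1+t_2+t_3+t_4-2c_1(V)$. The opposite Schubert divisor
has class $t_1+t_2-c_1(V)$. Hence
\[
[U_{2,4}]=2\,[\Omega^{(2,1)}]+(\alpha_1+2\alpha_2+\alpha_3)\,[\Omega^{(2,2)}].
\]
Ordinary cohomology detects only the first coefficient.
\end{example}

\begin{question}
Does Theorem~\ref{thm:main} extend to flag matroids, refining \cite{Li26}? The
proof of Lemma~\ref{lem:anti} permutes $k$ lines inside a single member $V$ of
the flag, and that symmetry is lost when several members meet $F_m$.
\end{question}

\end{document}
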